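\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{microtype}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\Ex}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\nb}{nb}
\DeclareMathOperator{\pr}{pr}

\title{Regular graphs whose Euclidean distortion\\
is polynomially smaller than their girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $c>0$ with the following
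property. For every $k\ge3$ and every sufficiently large $g$, some
$k$-regular graph of girth at least $g$ embeds in Euclidean space with
distortion at most $g^{1-c}$. Thus the linear lower bound conjectured
by Linial, London, and Rabinovich fails by a power of the girth, even
for cubic graphs. The proof constructs graphs of large girth whose
edges read and change few bits, and then passes to small covers
obtained from a locally testable code.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

In this paper, we construct regular graphs whose least Euclidean
distortion is smaller than their girth by a fixed power. The
construction works for every valency $k\ge3$, with an exponent that
does not depend on $k$.

Bourgain~\cite{Bourgain} showed that $O(\log n)$ distortion suffices
to embed any $n$-point metric in Euclidean space. Linial, London, and
Rabinovich~\cite{LLR} showed that expanders need this much distortion.
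They conjectured that a graph of girth $g$ and minimum valency at
least three needs distortion $\Omega(g)$. Linial, Magen, and
Naor~\cite{LMN} proved the lower bound $\Omega(\sqrt g)$ for regular
graphs. Bourgain's theorem, applied to graphs of logarithmic girth,
gives examples with distortion $O(g)$. The gap between these two
bounds is Open Problem~1 in Linial's survey~\cite{Linial}.

For distance-regular graphs the distortion is known exactly.
Following work of Vallentin~\cite{Vallentin}, Kurihara~\cite{Kurihara}
determined it from a Wirtinger inequality for the distance relations.
One of the proofs in~\cite{LMN} uses an inequality of the same kind,
since every regular graph has distance polynomials up to half its
girth. It is natural to ask how much the girth alone can force, by
these inequalities or by any others.

The closest earlier constructions concern $\ell_1$. Arzhantseva,
Guentner, and \v Spakula~\cite{AGS} used $\Z/2$-homology covers to find
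regular graphs of growing girth that embed coarsely in Hilbert space.
Ostrovskii~\cite{Ostrovskii} used these covers to obtain bounded
$\ell_1$-distortion. The order of such a cover is at least doubly
exponential in its girth. Its diameter is therefore at least
exponential, and these embeddings do not improve the Euclidean bound
$O(g)$.

Let $\Gamma=(X,E)$ be a finite connected graph with distance
$\partial$. The \emph{distortion} $\dist F$ of an injective map $F$
from $X$ to a Euclidean space is the product of the Lipschitz
constants of $F$ and $F^{-1}$. Let $c_2(\Gamma)$ be the infimum of
$\dist F$. Our main result is as follows.

\begin{theorem}
\label{thm:main}
There is an absolute constant $c>0$ such that, for every $k\ge3$ and
every $g\ge g_0(k)$, there is a finite connected $k$-regular graph
$\Gamma$ of girth at least $g$ with
\[
  c_2(\Gamma)\le g^{1-c}.
\]
\end{theorem}

Hence the conjecture of~\cite{LLR} is false even in the weakened form
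$c_2(\Gamma)\ge g^{1-o(1)}$ for cubic graphs. By~\cite{LMN}, the
constant $c$ cannot exceed $1/2$. The value given by our proof is very
small, and we do not decide whether the bound $\Omega(\sqrt g)$ is
sharp for regular graphs.

We deduce Theorem~\ref{thm:main} from the next theorem. It gives
graphs that behave like homology covers up to a polynomial scale,
while the logarithm of their order is within a factor $O(\log g)$ of
the least possible value.

\begin{theorem}
\label{thm:scale}
There is an absolute constant $0<\delta\le1/16$ such that, for every
$k\ge3$ and every sufficiently large $g$, there are a connected
$k$-regular graph $\Gamma=(X,E)$ of girth greater than $g$ with
$\log|X|=O(g\log g)$, and a map $f:X\to\ell_1$ with
\[
  \min\{\partial(x,y)/2,\ g^\delta\}\le\|f(x)-f(y)\|_1
  \le(\log g)^{O(1)}\,\partial(x,y)\qquad(x,y\in X).
\]
\end{theorem}

The proof has three parts. The homology cover records the set of edges
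that a walk has used an odd number of times. In
Section~\ref{sec:sketch}, we replace this record by a much shorter
linear sketch. In Section~\ref{sec:covers}, we consider graphs on bit
strings in which each edge reads and changes few bits. We show that
every such graph has a small cover with a good map to $\ell_1$.
In Section~\ref{sec:girth}, we construct graphs of this kind with
large girth. Section~\ref{sec:proof} combines these results and then
shortens the diameter by exchanging a sparse set of edges.

Several ideas come from theoretical computer science. Gopalan, Vadhan,
and Zhou~\cite{GVZ} identified locally testable codes with
$\ell_1$-embeddable Cayley graphs of binary vector spaces, and our
sketch is a code of this type. Reed--Muller codes, which are used in
this way in~\cite{BGHMRS}, have quasipolynomial size in our range of
parameters, whereas a power saving requires polynomial size. To obtain
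it, we adapt the interpolation argument of Guruswami, Umans, and
Vadhan~\cite{GUV} for Parvaresh--Vardy codes. We combine it with the
gluing method of plane and tensor tests~\cite{RS,BS} and with a
composition step in the spirit of~\cite{AS}. Consistent lists of local
values also occur in~\cite{DKRS,GK}. The tree in
Section~\ref{sec:covers} is modeled on Merkle trees and memory
checking~\cite{BEGKN}.

\section{Preliminaries}
\label{sec:preliminaries}

All graphs are finite. We often orient an edge from its \emph{tail} to
its \emph{head}, but walks may use it in either direction. A walk is
\emph{reduced} if it never immediately retraces an edge. Loops and
parallel edges count as cycles of length one and two. A cover of a
$k$-regular graph is $k$-regular, and passing to a cover does not
decrease the girth. We write $[n]=\{1,\ldots,n\}$. Circuits are
Boolean circuits of fan-in two.

We write $S+S'$ for the symmetric difference of finite sets. For a map
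$\pi$, let $\pi S$ be the image of $S$, and let $\pi_*S$ be the set of
points with an odd number of preimages in $S$. The operation $\pi_*$
is additive and respects composition. Moreover,
\begin{equation}
\label{eq:push}
  2|\pi S|-|S|\le|\pi_*S|\le|S|.
\end{equation}

The first lemma is the argument of Margulis~\cite{Margulis}.

\begin{lemma}
\label{lem:free}
For $s,t\ge1$, the group $\mathsf G(s,t)=\mathrm{SL}_2(\Z/2^{6st}\Z)$
contains elements $\gamma_i$, $0\le i<2^s$, in which no nonempty
reduced word of length at most $t$ is trivial. Multiplication by
$\gamma_i$, with $i$ as an input, has a circuit of size $(st)^{O(1)}$.
\end{lemma}

\begin{proof}
The matrices $A=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$
and $A^T$ freely generate a free group. Hence so do the matrices
\[
  \gamma_i=A^iA^TA^{-i}=\begin{pmatrix}1+4i&-8i^2\\2&1-4i\end{pmatrix}.
\]
The absolute row sums of $\gamma_i^{\pm1}$ are at most $2^{5s}$.
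A word of length at most $t$ thus has entries of absolute value at
most $2^{5st}$. If it is trivial modulo $2^{6st}$, it is trivial
over $\Z$.
\end{proof}

The next lemma is a case of~\cite[Theorem~3.5]{GUV}.

\begin{lemma}
\label{lem:GUV}
Fix $0<\eta\le1$. For $2\le K\le2^n$ and $n\ge2$, there is a map
$\nb:\{0,1\}^n\times[d]\to[L]$ with $d\le n^{O(1)}$ and
$L\le d^2K^{1+\eta}$, computed by a circuit of size $n^{O(1)}$, such
that $|\nb(S\times[d])|\ge\frac34d|S|$ whenever $|S|\le K$.
\end{lemma}

We use it in the manner of Siegel~\cite{Siegel}. Fill a table $Y$ of
length $L$ with independent uniform elements of a finite abelian
group. We call
\[
  \lambda\longmapsto\sum_{i=1}^dY(\nb(\lambda,i))
\]
a \emph{random tabulated function}. Its values at any $K$ or fewer
distinct points are independent and uniform. Indeed, by expansion,
some table entry occurs exactly once in the corresponding sums. We
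remove the point that uses it and apply induction.

We also use a theorem of Haxell~\cite{Haxell}.

\begin{lemma}
\label{lem:transversal}
If the vertices of a graph of maximum valency at most $\Delta$, where
$\Delta\ge1$, are partitioned into classes of size at least $2\Delta$,
then some independent set meets every class.
\end{lemma}

\section{A short linear sketch}
\label{sec:sketch}

A \emph{weighted Hamming norm} on $\F_2^N$ assigns to a vector the sum
of fixed positive weights over its nonzero coordinates. For a map
$\phi:E\to\F_2^N$ and a set $\mu\subseteq E$, put
$\phi(\mu)=\sum_{e\in\mu}\phi(e)$. This section proves the following
proposition.

\begin{proposition}
\label{prop:sketch}
There is an absolute constant $C_0$ with the following property. Let
$\Lambda$ be sufficiently large, and let $E\subseteq\F_2^\Lambda$ be
the common zero set of some polynomials of degree at most two. Then
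there are $N\le\Lambda^{C_0}$, a weighted Hamming norm on $\F_2^N$, and
a map $\phi:E\to\F_2^N$ with $\|\phi(e)\|\le2$ for all $e$, such that
every $\mu\subseteq E$ with $\|\phi(\mu)\|\le\Lambda$ admits a set
$\nu\subseteq E$ with
\[
  |\nu|\le2\|\phi(\mu)\|,\qquad \phi(\nu)=\phi(\mu),\qquad
  \sum_{e\in\nu}e=\sum_{e\in\mu}e.
\]
\end{proposition}

Let $h$ be a power of two, let $s\ge2$ be even, and let $D\ge1$. Put
\[
  U=\F_{h^s},\qquad \Omega=\F_{h^2}\subseteq U,\qquad n=h^2,
  \qquad\varepsilon=\frac{s^2D^2}{h}.
\]
We assume throughout this section that $\varepsilon\le1/(800D)$.
Vector spaces and tensor products are over $U$, and all spaces are
finite-dimensional. A set is \emph{small} if it has at most
$|U|^{1/2}$ elements. Let $U[z]_{<D}$ be the space of polynomials of
degree less than $D$. Expectations over $\alpha\in\Omega$ are uniform.

\begin{lemma}
\label{lem:lossless}
There is $\theta\in U[y]$ such that the linear maps
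\[
  \pi_\alpha:U[z]_{<D}\to U^2,\qquad
  \pi_\alpha(a)=\bigl(a(\theta(\alpha)),\,a(\theta(\alpha^h))\bigr)
  \qquad(\alpha\in\Omega)
\]
satisfy $\Ex_\alpha|(\pi_\alpha\otimes1)S|\ge(1-\varepsilon)|S|$ for
every space $M$ and every small set $S\subseteq U[z]_{<D}\otimes M$.
\end{lemma}

\begin{proof}
Choose $\beta$ of degree $sD$ over $\F_h$. For $0\le i<s$, define
$\beta_i$ by $\beta_i^{h^i}=\beta$. Each $\beta_i$ generates $U(\beta)$
over $U$, and no two of them are conjugate over $U$. The Chinese
remainder theorem gives $\theta\in U[y]$ of degree less than $sD$ with
$\theta(\beta_i)=\beta$ for all $i$.

For a uniformly random functional $\lambda$ on $M$, the map
$1\otimes\lambda$ kills a given nonzero vector with probability at most
$1/|U|$. Since $S$ is small, some $1\otimes\lambda$ is injective on
$S$. As $|(\pi_\alpha\otimes1)S|\ge|(\pi_\alpha\otimes\lambda)S|$, we
may assume that $M=U$.

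For $a\in S$ and $0\le i<s$, let $P_{a,i}(y)$ be obtained from
$a(\theta(y))$ by raising each coefficient to the power $h^i$. Its
degree is less than $sD^2$, and
$P_{a,i}(\xi^{h^i})=a(\theta(\xi))^{h^i}$ for all $\xi$. Hence
\begin{equation}
\label{eq:conjugates}
  P_{a,i}(\beta)=a(\beta)^{h^i},
\end{equation}
and $\pi_\alpha(a)$ determines every $P_{a,i}(\alpha)$ when
$\alpha\in\Omega$.

Put $n'=(1-\varepsilon)n=n-s^2D^2h$, and suppose that
$\sum_\alpha|\pi_\alpha S|<n'|S|$. Write $j_0,\ldots,j_{s-1}$ for the
digits of $j$ in base $h$. By counting coefficients, there is a
nonzero polynomial
\[
  R(y,Y_0,\ldots,Y_{s-1})=\sum_{0\le j<|S|}r_j(y)\,
     Y_0^{j_0}\cdots Y_{s-1}^{j_{s-1}},\qquad r_j\in U[y]_{<n'},
\]
that vanishes at
$(\alpha,P_{a,0}(\alpha),\ldots,P_{a,s-1}(\alpha))$ for all
$\alpha\in\Omega$ and $a\in S$. The polynomial
$R(y,P_{a,0}(y),\ldots,P_{a,s-1}(y))$ has degree less than
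$n'+s^2D^2h=n$, so it is zero. This remains true after we divide the
$r_j$ by their greatest common divisor. Then some $r_j(\beta)$ is
nonzero. By~\eqref{eq:conjugates}, the nonzero polynomial
$\sum_jr_j(\beta)Z^j$ has the $|S|$ distinct roots $a(\beta)$. Its
degree is less than $|S|$, a contradiction.
\end{proof}

By~\eqref{eq:push}, every small set $S$ satisfies
\begin{equation}
\label{eq:lossless}
  \Ex_\alpha|(\pi_\alpha\otimes1)_*S|\ge(1-2\varepsilon)|S|.
\end{equation}
Applying Lemma~\ref{lem:lossless} to $\{0,a\}$, we also see that any
collection of more than $2\varepsilon n$ of the maps $\pi_\alpha$ is
jointly injective.

Let $A$ be a nonzero subspace of $U[z]_{<D}$, and put
$V=A\otimes A\otimes A\otimes M$. For $t\in\{1,2,3\}$, let
$\pi_{t,\alpha}$ denote $\pi_\alpha$ acting on the $t$th factor.

\begin{lemma}
\label{lem:glue}
For $t\in\{1,2,3\}$ and $\alpha\in\Omega$, let $S_{t,\alpha}$ be a
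subset of the target of $\pi_{t,\alpha}$ on $V$. Suppose that
$\sum_{t,\alpha}|S_{t,\alpha}|\le|U|^{1/2}$ and
\begin{equation}
\label{eq:compatible}
  (\pi_{t',\alpha'})_*S_{t,\alpha}=(\pi_{t,\alpha})_*S_{t',\alpha'}
  \qquad(t\ne t',\ \alpha,\alpha'\in\Omega).
\end{equation}
Then some $S\subseteq V$ with
$|S|\le(1-2\varepsilon)^{-1}\max|S_{t,\alpha}|$ satisfies
$(\pi_{t,\alpha})_*S=S_{t,\alpha}$ for all $t$ and $\alpha$.
\end{lemma}

\begin{proof}
Put $\Sigma_t=\sum_\alpha|S_{t,\alpha}|$. Suppose that these sums are
not all zero, and assume by symmetry that $\Sigma_1$ is the largest.
We shall find $v\in V$ such that $\pi_{t,\alpha}v\in S_{t,\alpha}$ for
more than half of the pairs $(t,\alpha)$.

Choose $\alpha_1,\alpha_2,\alpha_3\in\Omega$ independently. Map each
$S_{t,\alpha_t}$ to $(U^2)^{\otimes3}\otimes M$ by the two maps
$\pi_{t',\alpha_{t'}}$ with $t'\ne t$. Let $\Delta_t$ be
$|S_{t,\alpha_t}|$ minus the size of its image. Two applications of
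Lemma~\ref{lem:lossless} give $\Ex\Delta_t\le2\varepsilon\Sigma_1/n$.
Call $(\alpha_2,\alpha_3)$ \emph{good} for $a\in S_{1,\alpha_1}$ if the
image of $a$ has at most one preimage in each of the three sets. This
fails for at most $2\Delta_1+\Delta_2+\Delta_3$ elements $a$. Hence we
can fix $\alpha_1$ and $a\in S_{1,\alpha_1}$ so that all but a fraction
$8\varepsilon$ of the pairs are good for $a$.

Consider a good pair. By~\eqref{eq:compatible}, the image of $a$ has an
odd number of preimages in each set. So it has unique preimages
$b\in S_{2,\alpha_2}$ and $b'\in S_{3,\alpha_3}$. Restricting
\eqref{eq:compatible} to the points above this image gives
\begin{equation}
\label{eq:triangle}
  \pi_{1,\alpha_1}b=\pi_{2,\alpha_2}a,\qquad
  \pi_{1,\alpha_1}b'=\pi_{3,\alpha_3}a,\qquad
  \pi_{3,\alpha_3}b=\pi_{2,\alpha_2}b'.
\end{equation}
No other element of $S_{2,\alpha_2}$ satisfies the first equation.
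Thus $b=b(\alpha_2)$ depends only on $\alpha_2$. Likewise,
$b'=b'(\alpha_3)$.

Let $I$ be the set of $\alpha_2$ that form a good pair with all but at
most $n/(10D)$ values of $\alpha_3$. Then
$|I|\ge(1-80D\varepsilon)n\ge0.9n$. Choose $I_0\subseteq I$ with
$|I_0|\le D$ such that $\iota=(\pi_\alpha)_{\alpha\in I_0}$ is injective
on $A$. Let $I'$ be the set of $\alpha_3$ that form a good pair with
every element of $I_0$. Then $|I'|\ge0.9n$, so
$\iota'=(\pi_\alpha)_{\alpha\in I'}$ is also injective. The two sides
of the last equation in~\eqref{eq:triangle} show that the array of its
values on $I_0\times I'$ belongs to
\[
  \bigl(A\otimes(U^2)^{I_0}\otimes\iota'A\otimes M\bigr)\cap
  \bigl(A\otimes\iota A\otimes(U^2)^{I'}\otimes M\bigr)
  =A\otimes\iota A\otimes\iota'A\otimes M.
\]
It is therefore the image of some $v\in V$, and
$\pi_{3,\alpha_3}v=b'(\alpha_3)$ for all $\alpha_3\in I'$. If
$\alpha_2\in I$, then $\pi_{2,\alpha_2}v$ and $b(\alpha_2)$ have the
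same image under $\pi_{3,\alpha_3}$ for at least $0.8n$ values of
$\alpha_3$. Hence they are equal. Thus
$\pi_{t,\alpha}v\in S_{t,\alpha}$ for at least $1.8n$ of the $3n$
pairs.

Replace every $S_{t,\alpha}$ by $S_{t,\alpha}+\{\pi_{t,\alpha}v\}$.
This preserves~\eqref{eq:compatible} and decreases the total size.
Repeat until all sets are empty, and let $S$ be the symmetric
difference of the sets $\{v\}$ used. Then $S$ is small and has the
required images. The bound on $|S|$ follows from~\eqref{eq:lossless}.
\end{proof}

We next iterate Lemma~\ref{lem:glue}. Let $W=U^4$ have basis
$e_0,\ldots,e_3$. Identify $U^2$ with the span of $e_0,e_1$, and put
$V_m=W^{\otimes m}$. If $\kappa\ge2$ and $4^\kappa\le D$, we identify
$V_\kappa$ with $U[z]_{<4^\kappa}$ by
\[
  e_{j_1}\otimes\cdots\otimes e_{j_\kappa}\longmapsto
  z^{j_1+4j_2+\cdots+4^{\kappa-1}j_\kappa}.
\]
Then $\pi_\alpha$ maps $V_\kappa$ to $W$. Each of its coordinates is a
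tensor product of functionals on $W$.

Let $\Pi$ be a set of linear maps $V_\kappa\to W$ that contains all
$\pi_\alpha$. A \emph{$\Pi$-contraction} of $V_m$ applies a member of
$\Pi$ to $\kappa$ consecutive factors. A \emph{$\Pi$-reduction} is a
composite of contractions, possibly the identity. It is
\emph{terminal} if its target has fewer than $3\kappa$ factors.
Repeated use of~\eqref{eq:lossless} gives the following uniqueness
property.
\begin{equation}
\label{eq:unique}
  \text{If $S+S'$ is small and $\sigma_*S=\sigma_*S'$ for all
  terminal $\sigma$, then $S=S'$.}
\end{equation}

\begin{lemma}
\label{lem:network}
Let $m\le D$ and $6n\ell\le|U|^{1/2}$. For each terminal
$\Pi$-reduction $\sigma$ of $V_m$, regarded as a linear map, let
$S_\sigma$ be a subset of its target with $|S_\sigma|\le\ell$. Suppose
that $S_{\rho\sigma}=\rho_*S_\sigma$ for every contraction $\rho$ of
that target. Then some $S\subseteq V_m$ with
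$|S|\le(1-2\varepsilon)^{-m}\ell\le2\ell$ satisfies
$\sigma_*S=S_\sigma$ for all terminal $\sigma$.
\end{lemma}

\begin{proof}
We use induction on $m$. If $m<3\kappa$, take $S=S_{\mathrm{id}}$.
Suppose that $m\ge3\kappa$. For each contraction $\rho$ of $V_m$, the
induction hypothesis gives a set $S_\rho$ of size at most
$(1-2\varepsilon)^{1-m}\ell$ with $\sigma_*S_\rho=S_{\sigma\rho}$ for
all terminal $\sigma$. Contractions $\rho,\rho'$ on disjoint intervals
commute. For such contractions, \eqref{eq:unique} gives
\begin{equation}
\label{eq:commute}
  \rho'_*S_\rho=\rho_*S_{\rho'}.
\end{equation}
Apply Lemma~\ref{lem:glue} to the first three disjoint intervals of
length $\kappa$. We obtain a set $S$ of the required size with
$(\pi_{t,\alpha})_*S=S_{\pi_{t,\alpha}}$.

Any contraction $\rho$ avoids one of these intervals, say the $t$th.
By~\eqref{eq:commute}, the set
$(\pi_{t,\alpha})_*(\rho_*S+S_\rho)$ is empty for every $\alpha$.
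Hence $\rho_*S=S_\rho$ by~\eqref{eq:lossless}. Every terminal
reduction of $V_m$ begins with a contraction, so the lemma follows.
\end{proof}

We apply Lemma~\ref{lem:network} twice. Contractions of many factors
keep the number of reductions polynomial. Contractions of two factors
then bring the targets down to bounded dimension.

\begin{proof}[Proof of Proposition~\ref{prop:sketch}]
Put $m_0=\lceil\log_4\Lambda\rceil$. Let $\kappa$ be least with
$D=4^\kappa\ge2m_0$. Choose $m_0\le m<m_0+\kappa$ with
$m\equiv1\pmod{\kappa-1}$. Then $m\le D\le8m$. Let $h$ be the power of
two in $[m^6,2m^6)$. We shall choose $s\le m$, so that
$\varepsilon\le64/m^2\le1/(800D)$ for large $\Lambda$.

Let $\pr:W\to W$ be the coordinate projection onto $U^2$. Let $\Pi_1$
consist of all maps $V_\kappa\to U^2\oplus U\oplus U=W$ of the form
\[
  (\pi_\alpha,\ \lambda,\ \lambda')\qquad\text{or}\qquad
  (\pi_\alpha\circ(\pr\otimes1),\ \lambda,\ \lambda'),
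\]
where each of $\lambda,\lambda'$ is zero or a coordinate functional,
and $\pr$ acts on the first factor. The $i$th coordinate of such a map
has the form $\lambda_{i,1}\otimes\cdots\otimes\lambda_{i,\kappa}$.
The map is therefore a composite of $\kappa-1$ maps $V_2\to W$ applied
to the first two factors. The first of these has $i$th coordinate
$\lambda_{i,1}\otimes\lambda_{i,2}$, and the later ones have $i$th
coordinate $e_i^*\otimes\lambda_{i,j}$. Let $\Pi_2$ consist of all
these maps and the maps $\pi_\alpha:V_2\to W$. Both $|\Pi_1|$ and
$|\Pi_2|$ are at most $m^{O(1)}=2^{O(\kappa)}$.

Let $\mathcal S$ be the set of maps $\sigma_2\sigma_1$, where
$\sigma_1$ is a terminal $\Pi_1$-reduction of $V_m$ and $\sigma_2$ is a
terminal $\Pi_2$-reduction of its target. The map $\sigma_1$ is
described by an ordered forest with $m$ leaves and at most
$m/(\kappa-1)$ inner nodes. Each inner node has $\kappa$ children and a
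label in $\Pi_1$. Listing the nodes in preorder shows that there are
at most $2^{2m+1}$ unlabeled forests. Consequently,
\[
  |\mathcal S|\le2^{2m+1}\,|\Pi_1|^{m/(\kappa-1)}\,
  (3\kappa|\Pi_2|)^{3\kappa}\le2^{C_1m},
\]
where $C_1$ is an absolute constant, independent of $s$. Let $s$ be
the least even integer with $h^s\ge(12n\Lambda2^{C_1m})^2$. Then
$|U|=2^{O(m)}$, and $s\le m$ for large $\Lambda$.

For $\omega\in\Omega^{(m-1)/(\kappa-1)}$, let $\tau_\omega:V_m\to U^2$
apply $\pi_{\omega_1},\pi_{\omega_2},\ldots$ in turn to the first
$\kappa$ factors. Then $\tau_\omega\in\mathcal S$.
By~\eqref{eq:lossless},
\begin{equation}
\label{eq:tags}
  \Ex_\omega|(\tau_\omega)_*S|\ge(1-2\varepsilon)^m|S|\ge\tfrac34|S|
  \qquad\text{for small }S\subseteq V_m.
\end{equation}
For any two coordinates $x_p,x_q$ of $V_m$, the map
\begin{equation}
\label{eq:tagged}
  x\longmapsto(\tau_\omega(x),x_p,x_q)
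\end{equation}
also belongs to $\mathcal S$. To see this, use one member of $\Pi_1$
of the first form and then members of the second form. Choose
$\lambda$ and $\lambda'$ so that the last two coordinates of $W$ select
the successive indices of $p$ and of $q$.

Since $\Lambda\le4^m$, we may regard $E$ as a subset of $V_m$. Let
$\F_2^N$ have one coordinate for each pair $(\sigma,y)$, where
$\sigma\in\mathcal S$ and $y$ lies in its target. Each target has at
most five factors, so $N\le|\mathcal S||U|^{4^5}=\Lambda^{O(1)}$. Let
$\phi(e)$ be the indicator of the pairs $(\sigma,\sigma e)$. Give
$(\sigma,y)$ the weight $1/|\mathcal S|+\Pr_\omega[\tau_\omega=\sigma]$.
Then $\|\phi(e)\|=2$, and
\begin{equation}
\label{eq:norm}
  \|\phi(\mu)\|=\Ex_{\sigma\in\mathcal S}|\sigma_*\mu|
  +\Ex_\omega|(\tau_\omega)_*\mu|.
\end{equation}

Suppose that $\|\phi(\mu)\|\le\Lambda$. Then
$|\sigma_*\mu|\le\ell:=\Lambda|\mathcal S|$ for every
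$\sigma\in\mathcal S$. For each terminal $\Pi_1$-reduction $\sigma_1$,
Lemma~\ref{lem:network} for $\Pi_2$ gives a set $S_{\sigma_1}$ of size
at most $2\ell$ with
$(\sigma_2)_*S_{\sigma_1}=(\sigma_2\sigma_1)_*\mu$ for all terminal
$\Pi_2$-reductions $\sigma_2$. Every $\Pi_1$-contraction $\rho$ is a
$\Pi_2$-reduction. Hence $S_{\rho\sigma_1}=\rho_*S_{\sigma_1}$
by~\eqref{eq:unique} for $\Pi_2$. Lemma~\ref{lem:network} for $\Pi_1$
now gives a small set $\nu\subseteq V_m$ with
\begin{equation}
\label{eq:same}
  \sigma_*\nu=\sigma_*\mu\qquad(\sigma\in\mathcal S).
\end{equation}
Equations~\eqref{eq:tags} and~\eqref{eq:norm} give
$|\nu|\le2\|\phi(\mu)\|$.

Apply~\eqref{eq:same} to the maps~\eqref{eq:tagged}. Since $U$ has
characteristic two, every polynomial $Q$ of degree at most two
satisfies
\begin{equation}
\label{eq:moments}
  \sum_{x\in\nu,\ \tau_\omega(x)=y}Q(x)
  =\sum_{x\in\mu,\ \tau_\omega(x)=y}Q(x)
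  \qquad\text{for all }\omega\text{ and }y.
\end{equation}
In particular, $\nu$ and $\mu$ have the same sum. It remains to prove
that $\nu\subseteq E$. The set $E$ is defined in $V_m$ by its given
equations, the equations $x_p^2=x_p$, and the vanishing of the unused
coordinates. Let $Q=0$ be one of these equations, and put
$S=\{x\in\nu:Q(x)\ne0\}$. If $S$ is nonempty, then~\eqref{eq:tags}
gives $\omega$ with $|\tau_\omega S|>|S|/2$. Some $y$ thus has exactly
one preimage in $S$. The left side of~\eqref{eq:moments} is then
nonzero, while the right side is zero. Hence $S$ is empty.
\end{proof}

\section{Covers of local graphs}
\label{sec:covers}

Let $w\ge2+\log_2L$. A \emph{$w$-local rule on $L$ bits} is a set
$\mathcal R\subseteq\{0,1\}^w$ of \emph{instructions}. Each instruction
specifies a nonempty set of at most $w$ positions in $[L]$, with an old
bit and a new bit for each position. We require that a circuit of size
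at most $w$ decides membership in $\mathcal R$ and outputs these data.

The rule defines a graph on $\{0,1\}^L$. If $x$ has the old bits of an
instruction $r$, then an edge with instruction $r$ runs from $x$ to the
string obtained by writing the new bits. A \emph{$w$-local graph on $L$
bits} is a connected component of such a graph.

\begin{theorem}
\label{thm:cover}
There is an absolute constant $C\ge1$ with the following property. Let
$\Gamma$ be a $w$-local graph on $L$ bits, and let $1\le b<L$ and
$T\ge2$ be integers. Then $\Gamma$ has a connected cover
$\widetilde\Gamma$ with at most
\[
  2^{(L/b)(wT)^C+(bwT)^C}
\]
sheets, and there is a map $f$ from its vertex set to $\ell_1$ with
\[
  \min\{\partial(v,v')/2,\ T\}\le\|f(v)-f(v')\|_1\le3w^2\,\partial(v,v').
\]
\end{theorem}

\begin{proof}
Divide $[L]$ into $\lceil L/b\rceil$ intervals of length $b$, the last
possibly shorter. Make them the leaves, in order, of a balanced binary
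tree with root $o$. This tree has at most $4L/b$ nodes. An instruction
\emph{touches} a node if one of its positions lies in that node or
below it. Each instruction touches the root, and it touches at most
$w^2$ nodes.

Put $t=6T$ and $\mathsf G_1=\mathsf G(w,t)$. Lemma~\ref{lem:free} gives
an element $\gamma_r\in\mathsf G_1$ for every instruction $r$. A
\emph{message} is a pair $\xi=(\sigma,r)\in\mathsf G_1\times\mathcal R$.
It touches the same nodes as $r$. Messages are encoded by $s=O(wT)$
bits, so each has an element $\gamma_\xi$ in
$\mathsf G_2=\mathsf G(s,t)$.

We first define a cover $\Gamma'$ of $\Gamma$. A vertex consists of a
vertex $x$ of $\Gamma$, a \emph{stamp} $\sigma_o\in\mathsf G_1$, and a
stamp $\sigma_u\in\mathsf G_2$ for every node $u\ne o$. An edge with
instruction $r$ that leaves this vertex has the message
$\xi=(\sigma_o,r)$. It replaces $\sigma_o$ by $\sigma_o\gamma_r$, and it
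replaces $\sigma_u$ by $\sigma_u\gamma_\xi$ at every other touched node.

The \emph{token} of a vertex $v$ at a node $u$ is
\[
  \tau_u(v)=\begin{cases}
   (u,\sigma_u,\sigma_{u'},\sigma_{u''}),&
       \text{$u$ has children $u',u''$},\\
   (u,\sigma_u,x|_u),&\text{$u$ is a leaf}.
  \end{cases}
\]
The tokens determine $v$. Let $B_u$ be the following graph on all
tuples of this shape at $u$. For each tuple and each message
$\xi=(\sigma,r)$ touching $u$, there is an edge with message $\xi$ from
the tuple to its update under the rules above, subject to two
conditions. If $u=o$, the tuple must have $\sigma_o=\sigma$. If $u$ is
a leaf, its bits must agree with the old bits of $r$ in $u$. Let $B$
be the disjoint union of the graphs $B_u$. An edge of $\Gamma'$
\emph{uses} one edge of $B_u$ for each touched node $u$, and it leaves
all other tokens unchanged.

An edge of $B_u$ is determined by its tail and the generator that
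multiplies $\sigma_u$. It is also determined by its head and that
generator. Hence a reduced walk in $B_u$ multiplies $\sigma_u$ by a
reduced word. In particular, $B$ has girth greater than $t$.

Encode the vertices of $B$ as distinct elements of a field of
characteristic two and degree $(bwT)^{O(1)}$. Put
$\chi(\tau)=(1,\tau,\ldots,\tau^{t-1})$. Any $t$ distinct vectors of
this form are linearly independent. A circuit of size $(bwT)^{O(1)}$
checks that a string is the encoding of an edge of $B$, and computes
$\chi(\text{tail})+\chi(\text{head})$. Identify each edge with the
list of the values of all inputs and gates of this circuit. Each gate
is described by an equation of degree at most two. After padding with
zeros, Proposition~\ref{prop:sketch} applies to the edge set of $B$,
with $T\le\Lambda\le(bwT)^{O(1)}$. Let $\phi$ be the resulting map to
$\F_2^N$.

Now form a cover of $\Gamma'$ by adding a coordinate $z\in\F_2^N$. Each
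edge adds to $z$ the sum of $\phi$ over the edges of $B$ that it uses.
Let $\widetilde\Gamma$ be a connected component. Each stamp has
$O(wT^2)$ bits, and $N\le(bwT)^{O(1)}$. This gives the bound on the
number of sheets. Weighted Hamming metrics embed isometrically in
$\ell_1$, so there is a map $f$ with
\[
  \|f(v)-f(v')\|_1=\|z+z'\|+|\{u:\tau_u(v)\ne\tau_u(v')\}|.
\]
This is at most $3w^2$ for adjacent vertices, which gives the upper
bound.

For the lower bound, suppose that $\Delta=\|f(v)-f(v')\|_1\le T$. We
must show that $\partial(v,v')\le2\Delta$. Choose any walk from $v$ to
$v'$, and let $\mu$ be the set of edges of $B$ that it uses an odd
number of times. Then $\phi(\mu)=z+z'$. Let $\bd\mu$ be the set of
vertices of odd degree in $\mu$. We have
\[
  \bd\mu=\sum_u\bigl(\{\tau_u(v)\}+\{\tau_u(v')\}\bigr),
  \qquad|\bd\mu|\le2T.
\]
Let $\nu$ be given by Proposition~\ref{prop:sketch}. Then
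$|\nu|\le2\Delta$, so $|\bd\nu|\le4T$. The last equality in that
proposition shows that $\chi$ has the same sum over $\bd\nu$ and
$\bd\mu$. Since $t=6T$, it follows that $\bd\nu=\bd\mu$. By the girth
of $B$, the set $\nu$ is a forest. Hence its part $\nu_u$ in $B_u$ is a
path from $\tau_u(v)$ to $\tau_u(v')$, which is empty if these tokens
are equal.

Let $\xi_1,\ldots,\xi_m$ be the messages along $\nu_o$, each with a
sign that records the direction of its edge. Then $m\le2\Delta$. The
stamps $\sigma_o$ along $\nu_o$ are distinct by Lemma~\ref{lem:free}.
A message determines these stamps at both ends of its edge. Hence
$\xi_1,\ldots,\xi_m$ are distinct, even when their signs are ignored.

We claim that, for every $u$, the signed messages along $\nu_u$ form
the subsequence of $\xi_1,\ldots,\xi_m$ that touches $u$. This holds
for $u=o$. Suppose that it holds for the parent of $u$. The token of
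the parent contains $\sigma_u$. So the stamps of $v$ and $v'$ at $u$
differ by the word given by this subsequence. That word is reduced,
because its messages are distinct. The same stamps also differ by the
reduced word read along $\nu_u$. Both words have length at most $2T$,
so they coincide by Lemma~\ref{lem:free}. This proves the claim.

We can therefore follow the signed messages $\xi_1,\ldots,\xi_m$ from
$v$ in $\widetilde\Gamma$, with each token moving along its path
$\nu_u$. At each step, the next edge of $\nu_o$ shows that the root
stamp is correct. The next edges at the touched leaves show that the
instruction applies in the required direction. This walk uses exactly
the edges of $\nu$, once each. Its end has the tokens of $v'$ and the
coordinate $z+\phi(\nu)=z'$. Hence it ends at $v'$, and
$\partial(v,v')\le m\le2\Delta$.
\end{proof}

\section{Local graphs of large girth}
\label{sec:girth}

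In this section, implied constants may depend on $k$ and $\eta$.

\begin{proposition}
\label{prop:girth}
Fix $k\ge3$ and $0<\eta\le1$. For every sufficiently large $g$, there
is a $k$-regular $(\log g)^{O(1)}$-local graph on at most
$g^{1+\eta}(\log g)^{O(1)}$ bits that has girth greater than $g$ and
at most $2^{O(g\log g)}$ vertices.
\end{proposition}

\begin{proof}
Let $J$ be least with $J^22^J\ge4g$. Put $p=J^9$, $\ell_0=J^2$, and
$\ell_{j+1}=\lfloor(2-1/J)\ell_j\rfloor$. Then
\[
  J^22^j/4\le\ell_j\le J^22^j\qquad(0\le j\le J),
\]
so $g\le\ell_J=O(g)$. We construct graphs $\Gamma_0,\ldots,\Gamma_J$,
each covering the one before. A vertex of $\Gamma_j$ is a list of
\emph{registers} $x_i\in\F_2^{N_i}$, $0\le i\le j$. Put
$M_j=N_0+\cdots+N_j$. Two vertices are \emph{separated} if, for some
$i$, their $i$th registers differ in at least $N_i/J^3$ positions.

Each edge $e$ of $\Gamma_j$ will have a label $\lambda_j(e)$. We shall
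ensure that every reduced walk of length $1\le m\le\ell_j$ in
$\Gamma_j$ has the following properties.
\begin{itemize}
\item[(A)] Its ends are separated.
\item[(B)] Its edges have at least $(1-j/J^3)m$ distinct labels.
\end{itemize}

Let $\Gamma_0$ have vertex set $\{0,1\}\times\mathsf G(k,\ell_0)$,
encoded by $N_0=O(J^2)$ bits. We call the first coordinate the
\emph{side}. For $a\in[k]$, an edge of \emph{type} $a$ runs from
$(0,\sigma)$ to $(1,\sigma\gamma_a)$. Its label consists of its type
and its tail. This graph is $k$-regular, and Lemma~\ref{lem:free}
gives (A) and (B).

Put $N_{j+1}=\lceil(1+1/J)M_j\rceil+3k\ell_j$. Then
$M_{j+1}\le(2+1/J)M_j+4k\ell_j$, and hence
\begin{equation}
\label{eq:memory}
  M_j=O(J^32^j)=O(J\ell_j)\qquad(0\le j\le J).
\end{equation}
All labels will be encoded by $J^{12}$ bits. We use random tabulated
functions on them with $K=\ell_J$. Positions in the $i$th register
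are identified with $\Z/N_i\Z$.

Suppose that $\Gamma_j$ and $\lambda_j$ are given, where $j<J$, and
write $N=N_{j+1}$. Let $F_j$ be a random tabulated function with values
in $(\Z/N\Z)^p$. Define $\Gamma_{j+1}$ by adding a register $x_{j+1}$.
An edge above $e$ adds to this register the $p$ unit vectors indexed
by $F_j(\lambda_j(e))$.

We first obtain (A). It is inherited when $m\le\ell_j$. Consider a
reduced walk in $\Gamma_j$ with $\ell_j<m\le\ell_{j+1}$. By (B), its
first $\ell_j$ edges have at least $(1-J^{-2})\ell_j$ distinct labels.
The number of labels that occur exactly once on the whole walk is
therefore at least
\[
  2(1-J^{-2})\ell_j-m\ge\frac{\ell_j}{2J}.
\]
These labels contribute $q\ge p\ell_j/(2J)\ge N\ln N$ independent
uniform unit vectors to the total change of $x_{j+1}$. Condition on
the contributions of the other labels. By Fourier inversion, the total
change takes any given value with probability at most
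\[
  2^{-N}\sum_{i=0}^N\binom Ni\left|1-\frac{2i}N\right|^q
  \le2^{1-N}\bigl(1+e^{-2q/N}\bigr)^N\le2^{2-N}.
\]
At most $2^{N/J^2}$ vectors have weight less than $N/J^3$, and there
are at most $2^{M_j+2k\ell_j}$ walks to consider. Thus (A) fails with
probability at most
\[
  2^{M_j+2k\ell_j+2-(1-J^{-2})N}<1.
\]
Fix $F_j$ for which (A) holds in $\Gamma_{j+1}$.

We next define the new labels. Let $H_j$ be a random tabulated function
with values in $\prod_{i\le j+1}(\Z/N_i\Z)^p$. Each value specifies $p$
positions in every register. Pull $\lambda_j$ back to $\Gamma_{j+1}$.
Let $\lambda_{j+1}(e)$ consist of $\lambda_j(e)$ and the bits of the
tail of $e$ at the positions $H_j(\lambda_j(e))$. Each step adds at
most $(J+1)p$ bits, so $J^{12}$ bits suffice for all labels.

Property (B) is inherited when $m\le\ell_j$. Consider a reduced walk in
$\Gamma_{j+1}$ with $\ell_j<m\le\ell_{j+1}$. By (A), its vertices are
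pairwise separated. Call an old label $\lambda$ on this walk
\emph{bad} if two of these vertices agree at all positions of
$H_j(\lambda)$. Distinct labels are bad independently, each with
probability at most
\[
  (m+1)^2(1-J^{-3})^p\le2^{-J^6}.
\]
So the probability of at least $m/(2J^3)$ bad labels is at most
$2^{m-J^3m/2}$. By~\eqref{eq:memory}, there are only $2^{O(J\ell_j)}$
such walks. Fix $H_j$ so that each has fewer than $m/(2J^3)$ bad
labels.

Split the walk into two parts of length at most $\ell_j$. In each part,
select one edge for every old label that occurs there and is not bad.
By (B) for $\Gamma_j$, we select at least
\[
  (1-j/J^3)m-m/J^3
\]
edges. Two selected edges with the same new label have the same type.
They also have the same tail, because their old label is not bad.
Hence they are the same edge. The walk repeats no edge, so this
proves (B).

By (A), the graph $\Gamma_J$ has girth greater than $\ell_J\ge g$.
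By~\eqref{eq:memory}, it has at most $2^{O(g\log g)}$ vertices. It
remains to realize its components as local graphs.

Use bit strings that hold all the registers and the $2J$ tables of the
functions $F_j$ and $H_j$. By Lemma~\ref{lem:GUV}, their length is at
most $g^{1+\eta}J^{O(1)}$. We allow arbitrary contents, reading table
entries modulo the relevant $N_i$ and allowing any matrix in $x_0$.
For $a\in[k]$, consider the following procedure on strings of side
zero. It computes $\lambda_0,\ldots,\lambda_{J-1}$ for type $a$ from the
unchanged string. It then makes the prescribed changes to
$x_1,\ldots,x_J$, multiplies the matrix by $\gamma_a$, and sets the
side to one. It never changes the tables. The change of $x_{j+1}$
depends only on $a$, the tables, and the old values of
$x_0,\ldots,x_j$. Thus the procedure is a bijection from the strings
of side zero to the strings of side one.

Let the procedure read every bit before changing it. It reads
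$J^{O(1)}$ bits. The position of each read is computed from the earlier
answers by a circuit of size $J^{O(1)}$, and so are the new bits. Take
as instructions the pairs consisting of a type $a$ and a sequence of
answers that gives side zero and is consistent at repeated positions.
They form a $J^{O(1)}$-local rule. Each string of side zero has the old
bits of exactly one instruction of each type. The strings that hold
our chosen tables and a matrix of determinant one form a union of
components of the resulting graph. This union is $\Gamma_J$, and any
one of its components has the required properties.
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:scale}]
Let $C$ be the constant in Theorem~\ref{thm:cover}, and put
\[
  \eta=\frac1{8C},\qquad\delta=\frac1{16C^2},\qquad
  b=\lceil g^{1/(4C)}\rceil,\qquad T=\lceil g^\delta\rceil.
\]
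Take the graph in Proposition~\ref{prop:girth}, and let $w$ and $L$ be
its parameters. Its girth forces $L=\Omega(g)$, so $b<L$. Since
$w=(\log g)^{O(1)}$, we have
\[
  (L/b)(wT)^C+(bwT)^C
  \le\bigl(g^{1-1/(16C)}+g^{1/4+1/(16C)}\bigr)(\log g)^{O(1)}\le g
\]
for large $g$. The cover in Theorem~\ref{thm:cover} therefore has
$2^{O(g\log g)}$ vertices. It is $k$-regular of girth greater than $g$,
and its map $f$ satisfies the required bounds.
\end{proof}

We now make the diameter nearly linear in the girth. The embedding has
to be changed only near the edges that are exchanged.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Gamma=(X,E)$ and $f$ be given by Theorem~\ref{thm:scale}, with
$20g$ in place of $g$. Put $T=g^\delta$ and $R=T^{1/3}$. By
Schoenberg's theorem~\cite{Schoenberg}, the kernel
$\exp(-\|a-a'\|_1/T)$ on $\ell_1$ is positive semidefinite. Hence there
are unit vectors $\Phi(x)$ with
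$\ip{\Phi(x)}{\Phi(y)}=\exp(-\|f(x)-f(y)\|_1/T)$. For large $g$, they
satisfy
\begin{equation}
\label{eq:Phi}
\begin{aligned}
  \|\Phi(x)-\Phi(y)\|&\le1/R&&\text{if }\partial(x,y)=1,\\
  \|\Phi(x)-\Phi(y)\|&\ge1&&\text{if }\partial(x,y)\ge2T.
\end{aligned}
\end{equation}

Choose a maximal set of centers at pairwise distance greater than $8g$.
Join each other vertex to a neighbor that is closer to this set. We
obtain a spanning forest whose trees have depth at most $8g$. Each
tree contains the ball of radius $4g$ about its center, so it has at
least $(k-1)^{4g}$ vertices.

A \emph{port} of a tree is an ordered pair $(u,v)$, where $u$ is in the
tree and $uv$ is an edge outside the forest. A tree with $n$ vertices
has $kn-2(n-1)\ge n$ ports. In each tree, choose $2^g$ disjoint
classes of $(k-1)^{3g}$ ports. Say that two ports conflict if a vertex
of one is at distance less than $g$ from a vertex of the other. Each
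port conflicts with $O((k-1)^g)$ others. By
Lemma~\ref{lem:transversal}, we can select $2^g$ ports in every tree so
that no two selected ports conflict.

Arrange the trees as the nodes of a rooted tree in which each node has
fewer than $2^g$ children. Since $\log|X|=O(g\log g)$, we can do this
with depth $O(\log g)$. For each parent and child, take unused selected
ports $(u,v)$ and $(u',v')$ of the two trees. Replace the edges $uv$
and $u'v'$ by the new edges $uu'$ and $vv'$. Let $\Gamma^*$ be the
resulting graph, with distance $\partial^*$. It is $k$-regular and
contains the spanning forest. Thus it is connected, and its diameter
is $O(g\log g)$.

Let $P$ be the set of ends of the new edges. These edges form a perfect
matching on $P$. A path in $\Gamma^*$ that joins two distinct vertices
of $P$ and uses only old edges has length at least $g$. This follows
from the choice of the ports, or from the girth of $\Gamma$ if both
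vertices come from one port. Consequently, $\Gamma^*$ has girth at
least $g$. Also, distinct vertices of $P$ at distance less than $g$ in
$\Gamma^*$ are joined by a new edge.

Let $e_x$ be the coordinate vector indexed by $x\in X$. Define
$F=F_1\oplus F_2\oplus F_3$ by
\[
  F_1(x)=\min\{\partial^*(x,P),R\}\,\Phi(x),\qquad
  F_2(x)=\sum_{p\in P}\max\{3T-\partial^*(x,p),0\}\,e_p,\qquad
  F_3(x)=e_x.
\]
The map $F_1$ vanishes at both ends of a new edge. By~\eqref{eq:Phi},
it changes by at most $2$ along an old edge. Since $6T+2<g$, at most
two coordinates of $F_2$ change along any edge, each by at most one.
Hence $F$ is $3$-Lipschitz on $\Gamma^*$.

The map $F_3$ gives $\|F(x)-F(y)\|\ge1$ for all $x\ne y$. Suppose that
$\partial^*(x,y)\ge5T$. If one of the two vertices is within distance
$2T$ of some $p\in P$, then their $p$th coordinates under $F_2$ differ
by at least $T\ge R$. Otherwise, a path of length less than $2T$ from
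$x$ in $\Gamma$ cannot reach $P$, so it is also a path in $\Gamma^*$.
Hence $\partial(x,y)\ge2T$, and~\eqref{eq:Phi} gives
$\|F_1(x)-F_1(y)\|\ge R$. In both cases, $\|F(x)-F(y)\|\ge R$.
Therefore
\[
  c_2(\Gamma^*)\le\dist F
  \le3\max\left\{5T,\ \frac{O(g\log g)}R\right\}
  =O\bigl(g^{1-\delta/3}\log g\bigr).
\]
The theorem follows with $c=\delta/4$.
\end{proof}

\end{document}
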